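\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{tm}{Theorem}[section]
\newtheorem{ap}{Assumption}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rk}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Exponential Interactions up to the Critical Charge]
{Stochastic Quantization of Exponential Interactions up to the Critical Charge via a Tamed Explicit Scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct and approximate the parabolic stochastic quantization of exponential interactions on the two-dimensional torus. The exponents may have any sign or direction, so that the sinh-Gordon and Toda models are included. In the whole subcritical range $\alpha^2<8\pi$ we prove strong existence and path-by-path uniqueness. We show that a fully discrete tamed scheme converges to the solution in mean square with an explicit algebraic order, uniformly in time, and that its invariant measure converges with the same order. At the critical charge $\alpha^2=8\pi$ the scheme still converges uniformly in time, and its limit is a strong solution that does not depend on the regularization. The proofs combine the nonexpansiveness of a tamed Euler step, which Cai and Liu exploited for polynomial drifts, with a convexity estimate for two stationary Langevin dynamics driven by the same noise.
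\end{abstract}

\maketitle

\section{Introduction}

Explicit approximation of dissipative SPDEs with polynomial drift is by now well understood. Taming, which goes back to \cite{HJK12}, restores the moment bounds that the Euler method loses, and error estimates on unbounded time intervals have been obtained in \cite{CL26, CLW26, HOS26, QW26}. Convergence rates are also available for some equations that need renormalization, such as the dynamical $\Phi^4_2$ model \cite{MZ21}. For the other classical family of two-dimensional Euclidean fields, the exponential interactions \cite{AHK74}, the situation is different. In a large part of the natural parameter range the dynamics itself has not been constructed.

The equation in question is
\begin{equation}\label{spde}
\partial_t\Phi=(\Delta-1)\Phi-\int_{\R^d}a\,{:}e^{a\cdot\Phi}{:}\,\nu(\dd a)+\sqrt2\,\dot W,
\qquad (t,x)\in\R_+\times\T^2 .
\end{equation}
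Here $\Phi$ has $d$ components, $\dot W$ is space-time white noise, $\nu$ is a finite positive measure, and the renormalized exponential is a Gaussian multiplicative chaos \cite{Kah85}. We call $\alpha:=\max\{|a|:a\in\operatorname{supp}\nu\}$ the charge. For $d=1$, the choice $\nu=\delta_\alpha$ gives the Liouville or $\exp(\Phi)_2$ model, and $\nu=\delta_\alpha+\delta_{-\alpha}$ gives the sinh-Gordon model. Massive Toda models correspond to measures $\nu$ carried by a multiple of the simple roots of a Lie algebra. The chaos, and with it the Gibbs measure, is nontrivial for $\alpha^2<8\pi$. After an additional logarithmic normalization this remains true for $\alpha^2=8\pi$.

Garban \cite{Gar20} and Oh, Robert and Wang \cite{ORW21} solved the scalar equation locally in time for $\alpha^2<8\pi/(3+2\sqrt2)$ by the Da Prato--Debussche method \cite{DD03}. The Liouville equation was solved globally for $\alpha^2<4\pi$ in \cite{HKK21, ORW21}, and for all $\alpha^2<8\pi$ by Hoshino, Kawabi and Kusuoka \cite{HKK23}. These global results use the sign of the drift: the difference between $\Phi$ and the linear solution is bounded on one side, so its exponential is bounded. This bound is lost when the exponents point in different directions. For sign-changing exponents the closest work is that of Kusuoka and Nagoji \cite{KN25}, who treat $d=1$ and $\alpha^2<4\pi$. See also \cite{BD21} for the elliptic sinh-Gordon equation in that range and \cite{AKMR23} for Dirichlet operators. To our knowledge, three questions have remained open:
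\begin{enumerate}
\item[(a)] strong well-posedness for sign-changing or vector exponents in the whole range $\alpha^2<8\pi$;
\item[(b)] construction of the dynamics at $\alpha^2=8\pi$, even for the Liouville model;
\item[(c)] a strong convergence rate of a fully discrete scheme, for any $\alpha>0$.
\end{enumerate}

Our starting point is an observation of Cai and Liu \cite[Lemma 3.2]{CL26} on the scheme of \cite{LS26}. Their tamed polynomial drift satisfies
\begin{equation}\label{CL}
f_\tau'+\tau|f_\tau'|^2\le K+K^2\tau ,
\end{equation}
although $|f_\tau'|$ is not bounded uniformly in the step size $\tau$. The explicit step is therefore as stable as the exact flow. This is what \eqref{spde} requires, because the derivative of its drift is a singular random measure. We tame the exponential potential so that a matrix form of \eqref{CL} holds with $K=0$ (Lemma \ref{lm-tame}). The error is then governed by residuals along an auxiliary process whose law is an explicit Gibbs measure, and no moment bound for the numerical solution is needed.

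We answer (a) in Theorem \ref{tm-wp}, (c) in Theorem \ref{tm-rate}, and (b) in Theorem \ref{tm-crit}. Let $\Phi$ be the stationary solution and $Y_n$ the scheme with frequencies up to $N$, started from the projection $P_N\Phi_0$. For $\tau\le N^{-2}$ we obtain
\begin{equation*}
\sup_{n\ge0}\E\|Y_n-P_N\Phi_{n\tau}\|_{L^2}^2\le C_\varepsilon N^{-\eta+\varepsilon},
\qquad
\eta=\begin{cases}
2-\dfrac{\alpha^2}{2\pi}, & \alpha^2\le\dfrac{8\pi}3,\\[2mm]
\dfrac{(8\pi-\alpha^2)^2}{16\pi\alpha^2}, & \dfrac{8\pi}3<\alpha^2<8\pi .
\end{cases}
\end{equation*}
For $\alpha^2=8\pi$ the left-hand side tends to zero when $\tau N^2\log N\to0$. The same bounds hold for the squared Wasserstein distance between the invariant measures (Theorem \ref{tm-erg}).

Two further ingredients take us beyond $4\pi$, where the chaos has no second moment. First, the Gibbs weight converts moments of order $p\in(1,2]$ under the free field into second moments under the interacting measure. Second, the distance between two stationary dynamics with convex potentials is bounded in terms of any positive moment, of order at most two, of the difference of the potentials (Lemma \ref{lm-stab}). The use of convexity in that lemma is akin to the evolution variational inequalities in \cite{ASZ09, DMM19}. In particular, Ambrosio, Savar\'e and Zambotti \cite{ASZ09} attach Markov processes to general log-concave measures and prove their stability in law. The present results concern solutions driven by a prescribed noise, the identification of their drift, and rates.

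We work with almost every initial datum with respect to the free field, and we do not claim that $\eta$ is optimal. At the critical charge we prove independence of the approximation, but neither a rate nor uniqueness among all solutions.

Section \ref{sec2} fixes the setting and defines the scheme. Section \ref{sec3} contains the a priori estimates. The solution is constructed, and the strong errors are bounded, in Section \ref{sec4}. Section \ref{sec5} treats ergodicity of the scheme.

\section{Preliminaries}\label{sec2}

This section lists the notation and the two parameter regimes, and then defines the scheme.

\subsection{Notations}

Let $\T^2=\R^2/\Z^2$, $e_k(x)=e^{2\pi ik\cdot x}$, $A=1-\Delta$ and $\lambda_k=1+4\pi^2|k|^2$. The space $H^s$ of $\R^d$-valued distributions has the norm $\|z\|_s^2=\sum_k\lambda_k^s|\hat z(k)|^2$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and pairing.

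Let $\mu_0$ be the free field, that is, the centered Gaussian measure on $H^{-1}$ with covariance $A^{-1}$ in the $L^2$ pairing. Its coordinate variable is $\phi$, and $\E_0$ denotes integration against $\mu_0$. The integral of $g$ against another measure $m$ is written $m(g)$. Let $W$ be a two-sided cylindrical Wiener process on $H^0$ with $W_0=0$. The process
\[
X_t=\sqrt2\int_{-\infty}^te^{-(t-s)A}\,\dd W_s
\]
is continuous in $H^{-1}$ and stationary with law $\mu_0$.

For $N\ge1$ let $\K_N=\{k\in\Z^2:|k|_\infty\le N\}$, let $P_N$ be the projection on these frequencies, and put $H_N=P_NH^0$. With $G$ the kernel of $A^{-1}$ and $|x|$ the distance to $0$ on the torus,
\begin{equation}\label{green}
G(x)=\frac1{2\pi}\log\frac1{|x|}+O(1),\qquad
\sum_{k\in\K_N}\lambda_k^{-1}=\frac1{2\pi}\log N+O(1).
\end{equation}
Let $h=1/(2N+1)$ and $\Lambda_N=h\Z^2/\Z^2$. For a function $g$ on $\Lambda_N$ we set $|g|_{\ell^q}^q=h^2\sum_{x\in\Lambda_N}|g(x)|^q$. Its trigonometric interpolant $I_Ng$ has frequencies in $\K_N$ and satisfies
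\[
\widehat{I_Ng}(k)=h^2\sum_{x\in\Lambda_N}g(x)e_{-k}(x)\quad(k\in\K_N),\qquad \|I_Ng\|=|g|_{\ell^2}.
\]
For a centered scalar Gaussian field $\Gamma$ we write $\EE(\Gamma)=\exp(\Gamma-\frac12\Var\Gamma)$. Constants $C,c>0$ may depend on $d$, $\nu$, the mollifier and auxiliary exponents. They never depend on $N$, $\tau$, time, $k$, or $a\in\operatorname{supp}\nu$.

\subsection{Main Assumptions}

One of the following two conditions is in force throughout.

\begin{ap}[Subcritical charge]\label{ap-sub}
The measure $\nu$ is a finite positive Borel measure on $\R^d$, and $0<\alpha^2<8\pi$.
\end{ap}

\begin{ap}[Critical charge]\label{ap-crit}
The measure $\nu$ is a finite positive combination of Dirac masses on $\R^d$, and $\alpha^2=8\pi$.
\end{ap}

Under Assumption \ref{ap-sub} we put
\begin{equation}\label{p-eta}
p=\min\Big\{2,\frac12+\frac{4\pi}{\alpha^2}\Big\}\in(1,2],\qquad
\eta=(p-1)\Big(2-\frac{p\alpha^2}{4\pi}\Big)>0 .
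\end{equation}
This is the exponent displayed in the introduction. Under Assumption \ref{ap-crit} we put $\eta=0$.

For $|a|^2<8\pi$, the chaos $M^a={:}e^{a\cdot\phi}{:}$ is the limit of the measure-valued martingale $\EE(a\cdot P_L\phi)\,\dd x$ as $L\to\infty$ \cite{Kah85}. For the critical case, fix an even $\rho\in C_c^\infty(\R^2)$ with $\rho\ge0$ and $\int\rho=1$. Put $\rho_L=L^2\rho(L\,\cdot)$ and
\[
s_L(a)=1\ \text{ if }|a|^2<8\pi,\qquad s_L(a)=\sqrt{\log L}\ \text{ if }|a|^2=8\pi .
\]
We use the following known result: for $|a|^2\le8\pi$,
\begin{equation}\label{gmc}
M_L^a:=s_L(a)\,\EE(a\cdot\rho_L*\phi)\,\dd x\longrightarrow M^a
\quad\text{weakly, in $\mu_0$-probability},
\end{equation}
where $M^a$ is a nonzero finite random measure independent of $\rho$. For $|a|^2<8\pi$ see \cite{Ber17}; the limit is the one defined above. For $|a|^2=8\pi$ see \cite{DRSV14}, \cite[Section 5]{JSW19} and the survey \cite{Pow21}. The critical result is stated there for planar fields with covariance $\log|x-y|^{-1}+g(x,y)$, where $g\in H^s_{\rm loc}$ for some $s>2$. It applies in charts of $\T^2$, because $2\pi G(x)+\log|x|$ belongs to $H^s$ near $0$ for every $s<3$.

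Define
\[
V=\int M^a(\T^2)\,\nu(\dd a),\qquad F=\int a\,M^a\,\nu(\dd a),\qquad
\mu=\frac{e^{-V}\mu_0}{\E_0e^{-V}} .
\]
Under Assumption \ref{ap-sub} the integrals are taken in $L^p(\mu_0)$, one Fourier coefficient at a time; the proof of Proposition \ref{prop-sub} shows that they exist. The measures $\mu$ and $\mu_0$ are equivalent. Equation \eqref{spde} means
\begin{equation}\label{see}
\Phi_t=\Phi_0-\int_0^t\big(A\Phi_s+F(\Phi_s)\big)\,\dd s+\sqrt2\,W_t\quad\text{in }H^{-3},\qquad t\ge0 .
\end{equation}

\subsection{Tamed scheme}

Let $N\ge2$ and let $\Pi_N$ be the Fourier multiplier with symbol
\[
\chi_N(k)=\begin{cases}
1_{\K_N}(k) & \text{under Assumption \ref{ap-sub}},\\
\hat\rho(k/\sqrt N)\,1_{\K_N}(k) & \text{under Assumption \ref{ap-crit}}.
\end{cases}
\]
Here $\hat\rho(\xi)=\int\rho(x)e^{-2\pi i\xi\cdot x}\dd x$, so $\Pi_N$ is a self-adjoint contraction. For $y\in\R^d$ put
\[
u_N(y)=\int s_{\sqrt N}(a)\exp\Big(a\cdot y-\frac{|a|^2}2\sum_k\frac{\chi_N(k)^2}{\lambda_k}\Big)\nu(\dd a).
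\]
Then
\begin{equation}\label{u-der}
|\nabla u_N|\le\alpha u_N,\qquad 0\le\nabla^2u_N\le\alpha^2u_N\,{\rm Id}.
\end{equation}
The discrete potential and its $L^2$ gradient are
\[
V_N(\phi)=h^2\sum_{x\in\Lambda_N}u_N(\Pi_N\phi(x)),\qquad
F_N(\phi)=\Pi_NI_N\big[\nabla u_N(\Pi_N\phi)\big].
\]
The function $V_N$ is nonnegative and convex. We write $w_N=w_N(\phi)$ for the grid function $u_N(\Pi_N\phi)$, so that
\begin{equation}\label{F-V}
V_N=|w_N|_{\ell^1},\qquad |\hat F_N(k)|\le\alpha V_N,\qquad \|F_N\|\le\alpha|w_N|_{\ell^2}.
\end{equation}

For $0<\tau\le N^{-2}$ the tamed drift is
\begin{equation}\label{F-tau}
F_{N,\tau}(\phi)=\Pi_NI_N\Big[\frac{\nabla u_N}{1+\alpha^2\tau u_N}(\Pi_N\phi)\Big].
\end{equation}
With $t_n=n\tau$ and $Y_0\in H_N$, the scheme is
\begin{equation}\label{scheme}
Y_{n+1}=e^{-\tau A}\big(Y_n-\tau F_{N,\tau}(Y_n)\big)
+\sqrt2\int_{t_n}^{t_{n+1}}e^{-(t_{n+1}-s)A}P_N\,\dd W_s .
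\end{equation}
As in \cite{JK09}, the stochastic integrals are Gaussian vectors that can be sampled exactly. For finitely supported $\nu$, one step costs $O(N^2\log N)$ operations.

\section{Uniform A Priori Estimates}\label{sec3}

We first compare the discrete interaction with the continuous one under $\mu_0$. We then turn to the tamed drift and the auxiliary process.

\subsection{Regularity of the interaction}

The first lemma controls interpolation of a Wick exponential whose field varies on a scale much larger than $h$.

\begin{lm}\label{lm-quad}
Fix $\delta\in(0,1)$, $b>0$, and a bounded function $\omega\ge0$ on $\R^2$ that decays faster than any power. Let $1\le L\le N^{1-\delta}$. Let $\Gamma$ be a real, centered, stationary Gaussian trigonometric polynomial whose covariance $K$ satisfies $\hat K(k)\le\lambda_k^{-1}\omega(k/L)$. Then
\[
\E\|I_N\EE(\Gamma)-\EE(\Gamma)\|^2\le C_{\delta,b,\omega}N^{-b}.
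\]
\end{lm}

\begin{proof}
By stationarity, the Fourier coefficients of $\EE(\Gamma)$ are orthogonal in $L^2(\Omega)$, with second moments $\widehat{e^K}(k)$. Interpolation moves each frequency outside $\K_N$ to its representative in $\K_N$ modulo $(2N+1)\Z^2$. Hence, for every $j\ge1$,
\[
\E\|I_N\EE(\Gamma)-\EE(\Gamma)\|^2=2\sum_{k\notin\K_N}\widehat{e^K}(k)
\le 2N^{-2j}\big((-\Delta)^je^K\big)(0).
\]
The hypothesis gives $e^{K(0)}\le CL^{C_0}$, with $C_0$ depending only on $\omega$, and $|\partial^\beta K|\le C_\beta L^{|\beta|}$ for $|\beta|\ge1$. The right-hand side is thus at most $C_jN^{C_0-2j\delta}$. Take $j$ large.
\end{proof}

Estimates in $L^p$ for increments of chaos approximations appear in \cite{HKK23}, and Fourier decay of the chaos is studied in \cite{GV23}. We need a version that includes the grid.

\begin{prop}\label{prop-sub}
Let Assumption \ref{ap-sub} hold and let $\varepsilon\in(0,\eta)$. Then
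\begin{equation}\label{sub-rate}
\E_0|V_N-V|^p+\sup_{k\in\Z^2}\E_0|\hat F_N(k)-\hat F(k)|^p\le CN^{-\eta+\varepsilon}.
\end{equation}
Moreover, $F_{2^j}\to F$ in $H^{-1}$ $\mu_0$-almost surely, and $\mu(\|F\|_{-1}^2)<\infty$.
\end{prop}

\begin{proof}
Fix $|a|\le\alpha$ and write $\EE_L=\EE(a\cdot P_L\phi)$ and $S_N(k)=\widehat{I_N\EE_N}(k)$. Let $\delta=\varepsilon/6$, $L=\lfloor N^{1-\delta}\rfloor$ and $N\le N'\le2N$. We claim that
\begin{equation}\label{claim}
\sup_k\E_0|S_{N'}(k)-\widehat{\EE_L}(k)|^p\le CN^{-\eta+\varepsilon}.
\end{equation}
By Lemma \ref{lm-quad}, we may replace $\EE_L$ by $I_{N'}\EE_L$ in \eqref{claim}. The difference then vanishes for $k\notin\K_{N'}$. For $k\in\K_{N'}$ it equals
\[
B=h^2\sum_{x}g(x)\big(\EE(\Gamma)(x)-1\big),\qquad g=\EE_Le_{-k},\quad \Gamma=a\cdot(P_{N'}-P_L)\phi ,
\]
where $h$, the sums and the discrete norms refer to $\Lambda_{N'}$.

The field $\Gamma$ is independent of $P_L\phi$. Its covariance $K$ has frequencies in $\K_{N'}$, and by \eqref{green}
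\[
\max_l\hat K(l)+\sum_l\hat K(l)^2\le CL^{-2},\qquad e^{K(0)}\le C(N/L)^4 .
\]
Note that $|e^K-1-K|\le K^2e^{K(0)}$. We apply the discrete Parseval identity to the kernel $K$ and Young's convolution inequality to the kernel $K^2$. This gives
\begin{align*}
\E_0\big[|B|^2\,\big|\,P_L\phi\big]
&=h^4\sum_{x,y}g(x)\overline{g(y)}\big(e^{K(x-y)}-1\big)\\
&\le\Big(\max_l\hat K(l)+e^{K(0)}|K|_{\ell^2}^2\Big)|g|_{\ell^2}^2
\le CN^{6\delta}\sum_x\big(h^2\EE_L(x)\big)^2 .
\end{align*}
Since $p/2\le1$, Jensen's inequality and subadditivity yield
\[
\E_0|B|^p\le CN^{6\delta}h^{2p}\sum_x\E_0\EE_L(x)^p
\le CN^{6\delta}N^{2-2p}N^{p(p-1)\alpha^2/(4\pi)}=CN^{-\eta+\varepsilon}.
\]
This proves \eqref{claim}.

Using \eqref{claim} for $N$ and $N'$, and summing over dyadic scales, we see that $S_N(k)$ converges in $L^p(\mu_0)$. The rate is that of \eqref{sub-rate}, uniformly in $k$ and $a$. By \eqref{claim} again, the limit is $\widehat{M^a}(k)$. We have $V_N=\int S_N(0)\,\nu(\dd a)$ and $\hat F_N(k)=\int aS_N(k)\,\nu(\dd a)$, so Minkowski's inequality gives \eqref{sub-rate}.

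For $|k|_\infty\ge3$ take $N=|k|_\infty-1$ in \eqref{sub-rate}. Then $\hat F_N(k)=0$, and therefore
\begin{equation}\label{decay}
\E_0|\hat F(k)|^p\le C(1+|k|)^{-\eta+\varepsilon},\qquad k\in\Z^2 ,
\end{equation}
the finitely many remaining $k$ being covered by \eqref{sub-rate} with $N=2$. By \eqref{F-V} we have $|\hat F(k)|\le\alpha V$. Since $V^{2-p}e^{-V}\le1$,
\[
\mu(\|F\|_{-1}^2)\le C\sum_k\lambda_k^{-1}\E_0|\hat F(k)|^p<\infty .
\]
Similarly,
\[
\|F_N-F\|_{-1}^2\le C(V_N+V)^{2-p}\sum_k\lambda_k^{-1}|\hat F_N(k)-\hat F(k)|^p .
\]
By \eqref{sub-rate} and \eqref{decay}, the last sum has expectation at most $CN^{-\eta+\varepsilon}\log N$. Along $N=2^j$ it therefore tends to zero almost surely, while $V_N\to V$ almost surely.
\end{proof}

At the critical charge $V$ is not integrable, and we use a fractional moment instead. The truncation in the next proof is standard for branching random walks; see \cite{AS14}.

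\begin{prop}\label{prop-crit}
Let Assumption \ref{ap-crit} hold. Then $\E_0|V_N-V|^{1/4}\to0$, and $\hat F_N(k)\to\hat F(k)$ in $\mu_0$-probability for every $k$.
\end{prop}

\begin{proof}
Let $L=\sqrt N$ and $a\in\operatorname{supp}\nu$. The field $a\cdot(1-P_N)\rho_L*\phi$ is independent of $\Pi_N\phi$, and its variance decays faster than any power of $N$. Together with Lemma \ref{lm-quad}, this gives
\begin{equation}\label{crit-grid}
\E_0\int_{\T^2}s_L(a)\big|I_N\EE(a\cdot\Pi_N\phi)-\EE(a\cdot\rho_L*\phi)\big|\,\dd x\longrightarrow0 .
\end{equation}
Since $\chi_N(k)\to1$, \eqref{gmc} shows that $V_N$ and $\hat F_N(k)$ converge in probability. By \eqref{crit-grid} and uniform integrability, it remains to bound $\E_0[M_L^a(\T^2)^{1/2}]$ uniformly in $N$. If $|a|^2<8\pi$, the mass has mean one. So let $|a|^2=8\pi$.

Put $n=\lceil\log_2L\rceil$. Attach independent $\mathcal N(0,4\log2)$ variables to the dyadic squares of generations $1,\dots,n$. For a square $Q$ of generation $j$, let $\Gamma(Q)$ be the sum of the variables of $Q$ and its ancestors, and set
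\[
\zeta(Q)=2j\log4-\Gamma(Q),\qquad \Theta_j=\sum_{Q\text{ of generation }j}e^{-\zeta(Q)} .
\]
Regard $\Gamma$ as a field that is constant on the squares of generation $n$. Then $\Theta_n=\int\EE(\Gamma)\,\dd x$. The covariance of $\Gamma$ is at most $-4\log(|x-y|+L^{-1})+C$. By \eqref{green}, that of $a\cdot\rho_L*\phi$ is at least $-4\log(|x-y|+L^{-1})-C$.

Kahane's inequality \cite{Kah85} states that the expectation of a concave function of $\int\EE(\cdot)\,\dd x$ decreases when the covariance increases pointwise. We apply it after adding an independent Gaussian constant of bounded variance to $a\cdot\rho_L*\phi$, and obtain
\[
\E_0[M_L^a(\T^2)^{1/2}]\le C\,\E[(\sqrt n\,\Theta_n)^{1/2}].
\]
The sequence $\Theta_j$ is a nonnegative martingale of mean one. Thus, for $b\ge0$, the event that $\zeta(Q)<-b$ for some $Q$ has probability at most $e^{-b}$. Under the weight $4^ne^{-\zeta(Q)}$, where $Q$ has generation $n$, the values of $\zeta$ along the ancestors of $Q$ form a centered Gaussian random walk. Such a walk stays above $-b$ for $n$ steps with probability at most $C(1+b)/\sqrt n$. Markov's inequality now gives
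\[
\PP(\sqrt n\,\Theta_n>t)\le e^{-b}+C(1+b)/t .
\]
The choice $b=\log t$ for $t\ge1$ yields the required bound.
\end{proof}

Let $\mu_N=e^{-V_N}\mu_0/\E_0e^{-V_N}$. Under either assumption $V_N\to V$ in probability, so the family $(V_N)$ is tight. Consequently
\begin{equation}\label{mu-N}
\inf_{N,N'}\E_0e^{-V_N-V_{N'}}>0,\qquad \mu_N\le C\mu_0,\qquad \sup_N\mu_N(V_N^4)<\infty ,
\end{equation}
and $\mu_N\to\mu$ in total variation. By \eqref{F-V} and $\sum_k\lambda_k^{-2}<\infty$, we also have
\begin{equation}\label{F-conv}
\|F_N\|_{-2}\le CV_N,\qquad F_N\to F\ \text{ in $H^{-2}$, in $\mu_0$-probability}.
\end{equation}

\subsection{Estimates of tamed drift and auxiliary process}

The next lemma is our counterpart of \eqref{CL}. It can also be read as an instance of the Baillon--Haddad theorem \cite{BH77}.

\begin{lm}\label{lm-tame}
For $y\in H_N$, the derivative $B=DF_{N,\tau}(y)$ is self-adjoint on $H_N$, and $-B+\tau B^2\le0$. The map $T={\rm Id}-\tau F_{N,\tau}$ satisfies
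\begin{equation}\label{nonexp}
\|T(y)-T(y')\|\le\|y-y'\|,\qquad y,y'\in H_N .
\end{equation}
Moreover,
\begin{equation}\label{tame-err}
\|F_N-F_{N,\tau}\|_{-1}^2\le C\tau\log N\;V_N\,|w_N|_{\ell^2}^2 .
\end{equation}
\end{lm}

\begin{proof}
The vector field in \eqref{F-tau} is the gradient of $u_{N,\tau}=(\alpha^2\tau)^{-1}\log(1+\alpha^2\tau u_N)$. The function $1+\alpha^2\tau u_N$ is the Laplace transform of a positive measure on the ball $\{|a|\le\alpha\}$. The Hessian of its logarithm is the covariance matrix of a probability measure on that ball. Hence $0\le\nabla^2u_{N,\tau}\le\tau^{-1}{\rm Id}$. For $z\in H_N$,
\[
\langle Bz,z\rangle=h^2\sum_x\Pi_Nz(x)\cdot\nabla^2u_{N,\tau}(\Pi_Ny(x))\,\Pi_Nz(x)\in[0,\tau^{-1}\|z\|^2].
\]
So $-B+\tau B^2\le0$ and $\|{\rm Id}-\tau B\|\le1$. Integration along the segment from $y'$ to $y$ gives \eqref{nonexp}.

By \eqref{u-der}, $|\nabla u_N-\nabla u_{N,\tau}|\le Cu_N\min\{1,\tau u_N\}$. Each Fourier coefficient of $F_N-F_{N,\tau}$ is therefore bounded both by $CV_N$ and by $C\tau|w_N|_{\ell^2}^2$. Multiply the two bounds and use \eqref{green} to get \eqref{tame-err}.
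\end{proof}

\begin{lm}\label{lm-mom}
Under either assumption, $\mu_N\big((1+V_N)|w_N|_{\ell^2}^2\big)\le CN^{2-\eta}$.
\end{lm}

\begin{proof}
The numbers $h^2w_N(x)$ are nonnegative with sum $V_N$. Under Assumption \ref{ap-crit} we use $|w_N|_{\ell^2}^2\le h^{-2}V_N^2$ and \eqref{mu-N}. Under Assumption \ref{ap-sub} we use
\[
|w_N|_{\ell^2}^2\le h^{-2}V_N^{2-p}\sum_x(h^2w_N(x))^p .
\]
The factor $(1+V_N)V_N^{2-p}e^{-V_N}$ is bounded. By Minkowski's inequality and \eqref{green}, $\E_0w_N(x)^p\le CN^{p(p-1)\alpha^2/(4\pi)}$. The claim follows from \eqref{p-eta}.
\end{proof}

We now define the auxiliary process. Let $\mathcal U$ be the class of smooth convex functions $U\ge0$ in $L^2(\mu_0)$ such that $U=U\circ P_J$ for some $J$. For $U\in\mathcal U$ put $\mu_U=e^{-U}\mu_0/\E_0e^{-U}$, and consider on $H_J$ the equation
\begin{equation}\label{aux}
\dd\Psi=-(A\Psi+\nabla U(\Psi))\,\dd t+\sqrt2\,P_J\,\dd W .
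\end{equation}
This is a finite-dimensional Langevin equation with a strongly convex potential. It is globally well posed and reversible with respect to $(P_J)_*\mu_U$. Two solutions with the same noise approach each other at least like $e^{-t}$.

Hence the solutions started from $0$ at time $t_0$ converge as $t_0\to-\infty$. The limit $\Psi^U$ is the stationary solution of \eqref{aux}. It is a function of the past increments of $W$, and it commutes with time shifts. We set
\[
\Phi^U=\Psi^U+(1-P_J)X .
\]
This process does not depend on the choice of $J$ and has marginal law $\mu_U$. Any finite family of such processes is jointly stationary. Our auxiliary process is $\Phi^N:=\Phi^{V_N}$, and we write $\Psi^N=P_N\Phi^N$.

\section{Uniform Strong Error Estimates}\label{sec4}

We show that $\Phi^N$ converges to a solution and that the scheme stays close to $\Psi^N$. The two regimes are then treated in turn.

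\subsection{Error estimates of auxiliary process}

\begin{lm}\label{lm-stab}
For $U,U'\in\mathcal U$, $q\in(0,2]$ and $t\in\R$,
\[
\E\|\Phi^U_t-\Phi^{U'}_t\|_1^2\le\frac{16}{q^2}\,\frac{\E_0|U-U'|^q}{\E_0e^{-U-U'}} .
\]
\end{lm}

\begin{proof}
The difference $z=\Phi^U-\Phi^{U'}$ takes values in a fixed space $H_J$ and is differentiable in time. By convexity of $U$ and of $U'$,
\begin{align*}
\frac12\frac{\dd}{\dd t}\|z\|^2+\|z\|_1^2
&=-\langle\nabla U(\Phi^U),z\rangle+\langle\nabla U'(\Phi^{U'}),z\rangle\\
&\le U(\Phi^{U'})-U(\Phi^U)+U'(\Phi^U)-U'(\Phi^{U'}).
\end{align*}
We integrate over a unit time interval and take expectations. The boundary terms are finite and cancel by joint stationarity. With $D=U'-U$ we obtain
\begin{equation}\label{jeffreys}
\E\|\Phi^U_t-\Phi^{U'}_t\|_1^2\le\mu_U(D)-\mu_{U'}(D).
\end{equation}

Now let $U_s=U+sD\in\mathcal U$ for $s\in[0,1]$, and let $v(s)$ be the variance of $D$ under $\mu_{U_s}$. The function $v$ is continuous on $[0,1]$, and $\frac{\dd}{\dd s}\mu_{U_s}(D)=-v(s)$. Applied to $U_s$ and $U_{s'}$ with $s<s'$, \eqref{jeffreys} reads
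\[
\E\|\Phi^{U_s}_t-\Phi^{U_{s'}}_t\|_1^2\le(s'-s)\int_s^{s'}v(r)\,\dd r .
\]
Take square roots, sum over a partition of $[0,1]$, and let its mesh tend to zero. This gives
\[
\big(\E\|\Phi^U_t-\Phi^{U'}_t\|_1^2\big)^{1/2}\le\int_0^1\sqrt{v(s)}\,\dd s .
\]
Put $\sigma=\min\{s,1-s\}$. Since $U,U'\ge0$, we have $\sigma|D|\le U_s\le U+U'$. Using $x^{2-q}e^{-x}\le1$ for $x\ge0$, we get
\[
v(s)\le\frac{\E_0[D^2e^{-\sigma|D|}]}{\E_0e^{-U-U'}}\le\sigma^{q-2}\,\frac{\E_0|D|^q}{\E_0e^{-U-U'}} .
\]
Finally, $\int_0^1\sigma^{q/2-1}\,\dd s\le4/q$.
\end{proof}

\begin{prop}\label{prop-lim}
Under either assumption there is a stationary process $(\Phi_t)_{t\in\R}$, continuous in $H^{-1}$ and adapted to the increments of $W$, with the following properties. Its marginal law is $\mu$, it satisfies \eqref{see}, and
\[
\kappa_N:=\sup_t\E\|\Phi^N_t-\Phi_t\|_1^2\longrightarrow0 .
\]
Under Assumption \ref{ap-sub}, $\kappa_N\le C_\varepsilon N^{-\eta+\varepsilon}$ for every $\varepsilon>0$.
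\end{prop}

\begin{proof}
Apply Lemma \ref{lm-stab} to $V_N$ and $V_{N'}$, with $q=p$ in the subcritical case and $q=1/4$ in the critical case. By \eqref{mu-N} and Propositions \ref{prop-sub} and \ref{prop-crit}, $\Phi^N_t-X_t$ is Cauchy in $L^2(\Omega;H^1)$, uniformly in $t$. Letting $N'\to\infty$ gives the assertions on $\kappa_N$.

We choose a jointly measurable version of the limit $\Phi$. It is adapted and commutes with time shifts. Its marginal law is $\mu$, because $\mu_N\to\mu$.

To identify the drift, write
\[
F_N(\Phi^N_t)-F(\Phi_t)=(F_N-F_J)(\Phi_t^N)+\big(F_J(\Phi^N_t)-F_J(\Phi_t)\big)+(F_J-F)(\Phi_t).
\]
The laws of $\Phi^N_t$ and $\Phi_t$ are bounded by $C\mu_0$. By \eqref{F-conv}, the first and third terms are small in probability in $H^{-2}$ when $J$ is large, uniformly in $N\ge J$. For fixed $J$ the middle term tends to zero in probability, since $F_J$ is continuous on $H^{-1}$. By \eqref{mu-N} and \eqref{F-conv}, the variables $F_N(\Phi^N_t)$ are bounded in $L^4(\Omega;H^{-2})$. Hence $F_N(\Phi^N_t)\to F(\Phi_t)$ in $L^2(\Omega;H^{-2})$, and by stationarity the convergence is uniform in $t$.

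Variation of constants and stationarity give $\Phi^N_t=X_t-\int_{-\infty}^te^{-(t-s)A}F_N(\Phi^N_s)\,\dd s$. In the limit, for each $t$ almost surely,
\[
\Phi_t=X_t-\int_{-\infty}^te^{-(t-s)A}F(\Phi_s)\,\dd s .
\]
Since $F(\Phi)\in L^2_{\rm loc}(\R;H^{-2})$ almost surely, the right-hand side is continuous in $H^{-1}$. We take it as our version of $\Phi$. It satisfies \eqref{see}.
\end{proof}

The temporal error is estimated along the stationary auxiliary process only.

\begin{lm}\label{lm-time}
Under either assumption, for $\tau\le N^{-2}$, every square integrable $H_N$-valued $Y_0$, and all $n\ge0$,
\[
\E\|Y_n-\Psi^N_{t_n}\|^2\le e^{-t_n}\E\|Y_0-\Psi^N_0\|^2+C\tau N^{2-\eta}\log N .
\]
\end{lm}

\begin{proof}
Write $\Psi=\Psi^N$ and $z_n=Y_n-\Psi_{t_n}$. Subtracting the mild form of \eqref{aux} from \eqref{scheme} gives
\[
z_{n+1}=e^{-\tau A}\big(T(Y_n)-T(\Psi_{t_n})\big)+R_n,
\]
where
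\[
R_n=\int_0^\tau\big[e^{-(\tau-s)A}F_N(\Psi_{t_n+s})-e^{-\tau A}F_{N,\tau}(\Psi_{t_n})\big]\dd s .
\]
On the $k$-th mode we use the inequality $|\theta x+y|^2\le\theta|x|^2+(1-\theta)^{-1}|y|^2$ with $\theta=e^{-\tau\lambda_k}$. Here $\theta\le e^{-\tau}$. Also $1-\theta\ge c\tau\lambda_k$, because $\tau\lambda_k\le1+8\pi^2$ on $\K_N$. By \eqref{nonexp},
\begin{equation}\label{rec}
\|z_{n+1}\|^2\le e^{-\tau}\|z_n\|^2+C\tau^{-1}\|R_n\|_{-1}^2 .
\end{equation}

By stationarity it suffices to estimate $R_0$. Its integrand is $J_1+J_2+J_3$, where
\begin{gather*}
J_1=e^{-(\tau-s)A}\big(F_N(\Psi_s)-F_N(\Psi_0)\big),\qquad
J_2=e^{-(\tau-s)A}(1-e^{-sA})F_N(\Psi_0),\\
J_3=e^{-\tau A}(F_N-F_{N,\tau})(\Psi_0).
\end{gather*}
The diffusion $\Psi$ is reversible with Dirichlet form $\mu_N(\|\nabla g\|^2)$. For smooth real $g$ on $H_N$ with $g,\nabla g\in L^2(\mu_N)$, the spectral theorem and $1-e^{-x}\le x$ give
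\[
\E|g(\Psi_s)-g(\Psi_0)|^2\le2s\,\mu_N(\|\nabla g\|^2).
\]
Let $g$ be the real or imaginary part of a component of $\hat F_N(k)$. By \eqref{u-der} and the Cauchy--Schwarz inequality, $\|\nabla g\|\le\alpha^2|w_N|_{\ell^2}$. Summing over $k\in\K_N$ with the weights $\lambda_k^{-1}$, we find
\[
\E\|J_1\|_{-1}^2\le C\tau\log N\;\mu_N(|w_N|_{\ell^2}^2).
\]
From $(1-e^{-x})^2\le x$ and \eqref{F-V} we get $\E\|J_2\|_{-1}^2\le C\tau\,\mu_N(|w_N|_{\ell^2}^2)$. The term $J_3$ is bounded by \eqref{tame-err}. With Lemma \ref{lm-mom}, these three bounds give
\[
\E\|R_n\|_{-1}^2\le C\tau^3N^{2-\eta}\log N .
\]
Insert this in \eqref{rec} and iterate, using $(1-e^{-\tau})^{-1}\le2/\tau$.
\end{proof}

\begin{prop}\label{prop-strong}
Under either assumption, let $\Phi$ be the process of Proposition \ref{prop-lim}.
\begin{enumerate}
\item If $\tau\le N^{-2}$ and $Y_0=P_N\Phi_0$, then
\begin{equation}\label{total}
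\sup_{n\ge0}\E\|Y_n-P_N\Phi_{t_n}\|^2\le C\big(\kappa_N+\tau N^{2-\eta}\log N\big).
\end{equation}
\item There is a Borel map $\mathcal S$ such that $(\Phi_t)_{t\ge0}=\mathcal S(\Phi_0,(W_t)_{t\ge0})$ almost surely. For $\mu_0$-almost every $\phi$, the process $\mathcal S(\phi,W)$ starts from $\phi$, is adapted to $(W_t)_{t\ge0}$, and satisfies \eqref{see} almost surely.
\item The process $\Phi$ is Markov and reversible with respect to $\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from Lemma \ref{lm-time}, Proposition \ref{prop-lim} and the triangle inequality.

For (2), take $\tau=N^{-3}$ and $n=\lfloor t/\tau\rfloor$. By \eqref{total} and path continuity, $Y_n\to\Phi_t$ in probability in $H^{-1}$. Each $Y_n$ is a function of $\Phi_0$ and $(W_s)_{0\le s\le t}$, so the same holds for $\Phi_t$ up to a null set. Using rational $t$ and continuity we obtain $\mathcal S$. The datum $\Phi_0$ has law $\mu\sim\mu_0$ and is independent of $(W_t)_{t\ge0}$. The remaining claims in (2) follow from Fubini's theorem.

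For (3), shift invariance gives $\Phi_{t+\cdot}=\mathcal S(\Phi_t,W_{t+\cdot}-W_t)$ almost surely, and the shifted noise is independent of the past. The pair $(\Phi_0,\Phi_t)$ is exchangeable, being the limit of the exchangeable pairs $(\Phi^N_0,\Phi^N_t)$.
\end{proof}

\subsection{Well-posedness and error estimate in subcritical case}

Let $\mathcal G$ be the Borel set of all $\phi\in H^{-1}$ for which $F_{2^j}(\phi)$ converges in $H^{-1}$. By Proposition \ref{prop-sub}, $\mu_0(\mathcal G)=1$, and the limit is a version of $F$. We use this version from now on in the subcritical case.

Given a path of $W$, a \emph{solution} is a path $\Phi\in C(\R_+;H^{-1})$ that satisfies \eqref{see} together with
\begin{equation}\label{class}
\Phi_t\in\mathcal G\ \text{ for almost every }t,\qquad F(\Phi)\in L^2_{\rm loc}(\R_+;H^{-1}).
\end{equation}
For a process whose marginal laws are absolutely continuous with respect to $\mu_0$, the first condition is automatic and the choice of version is immaterial.

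\begin{tm}\label{tm-wp}
Let Assumption \ref{ap-sub} hold. For $\mu_0$-almost every $\phi$, the adapted process $\mathcal S(\phi,W)$ is almost surely a solution with initial datum $\phi$. The measure $\mu$ is invariant and reversible for this dynamics. If $\Phi,\Phi'$ are any two solutions for the same path of $W$ and $\Phi_0-\Phi_0'\in H^0$, then
\begin{equation}\label{contr}
\|\Phi_t-\Phi'_t\|\le e^{-t}\|\Phi_0-\Phi'_0\|,\qquad t\ge0 .
\end{equation}
In particular, the solution is unique path by path.
\end{tm}

\begin{proof}
The stationary process of Proposition \ref{prop-lim} has marginal law $\mu$. It satisfies \eqref{class} almost surely, because $\mu(\mathcal G)=1$ and $\mu(\|F\|_{-1}^2)<\infty$ by Proposition \ref{prop-sub}. Existence and reversibility now follow from Proposition \ref{prop-strong} and Fubini's theorem.

Let $z=\Phi-\Phi'$ and $g=F(\Phi)-F(\Phi')\in L^2_{\rm loc}(\R_+;H^{-1})$. Then $\dot z+Az=-g$ and $z_0\in H^0$. Comparing Fourier coefficients, we see that $z$ is the variational solution of this linear equation. Thus $z\in C(\R_+;H^0)\cap L^2_{\rm loc}(\R_+;H^1)$, and
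\[
\frac12\frac{\dd}{\dd t}\|z\|^2+\|z\|_1^2=-\langle g,z\rangle\quad\text{for almost every }t .
\]
For almost every $t$ we have $\Phi_t,\Phi'_t\in\mathcal G$ and $z_t\in H^1$. At such times, convexity of $V_{2^j}$ gives
\[
\langle g_t,z_t\rangle=\lim_{j\to\infty}\langle F_{2^j}(\Phi_t)-F_{2^j}(\Phi'_t),\Phi_t-\Phi'_t\rangle\ge0 .
\]
Since $\|z\|_1\ge\|z\|$, \eqref{contr} follows.
\end{proof}

\begin{tm}\label{tm-rate}
Let Assumption \ref{ap-sub} hold and let $\varepsilon>0$. Let $\Phi$ be the solution with an initial datum that is independent of $(W_t)_{t\ge0}$ and has a law bounded by $K\mu$, for some $K\ge1$. Let $Y_0=P_N\Phi_0$. Then, for all $N\ge2$ and $0<\tau\le N^{-2}$,
\[
\sup_{n\ge0}\E\big[\|Y_n-P_N\Phi_{t_n}\|^2+\|Y_n-\Phi_{t_n}\|_{-1}^2\big]\le C_\varepsilon K\,N^{-\eta+\varepsilon}.
\]
\end{tm}

\begin{proof}
The quantity under the expectation is a nonnegative function of $\Phi_0$ and $(W_t)_{t\ge0}$. We may therefore assume that $\Phi_0$ has law $\mu$ and $K=1$. The first term is bounded by \eqref{total} and Proposition \ref{prop-lim}. For the second we add
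\[
\E\|(1-P_N)\Phi_{t_n}\|_{-1}^2\le C\,\E_0\|(1-P_N)\phi\|_{-1}^2\le CN^{-2},
\]
and note that $\eta<2$.
\end{proof}

\subsection{Existence and error estimate in critical case}

\begin{tm}\label{tm-crit}
Let Assumption \ref{ap-crit} hold.
\begin{enumerate}
\item Equation \eqref{see} has a stationary solution $\Phi$ with marginal law $\mu$. It is a reversible Markov process, and $\Phi_t-X_t\in L^2(\Omega;H^1)$. For $\mu_0$-almost every $\phi$, the process $\mathcal S(\phi,W)$ is adapted to $W$ and satisfies \eqref{see} with initial datum $\phi$.
\item If $Y_0=P_N\Phi_0$, then $\sup_{n\ge0}\E\|Y_n-P_N\Phi_{t_n}\|^2\to0$ as $N\to\infty$ with $\tau N^2\log N\to0$.
\item If $U_j\in\mathcal U$ and $\E_0|U_j-V|^q\to0$ for some $q>0$, then
\[
\sup_t\E\|\Phi^{U_j}_t-\Phi_t\|_1^2\longrightarrow0 .
\]
In particular, $\Phi$ does not depend on the mollifier $\rho$.
\end{enumerate}
\end{tm}

\begin{proof}
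Parts (1) and (2) are Propositions \ref{prop-lim} and \ref{prop-strong} with $\eta=0$.

For (3) we may assume $q\le1/4$. Apply Lemma \ref{lm-stab} to $U_j$ and $V_N$, and let $N\to\infty$. By Propositions \ref{prop-crit} and \ref{prop-lim},
\[
\E\|\Phi^{U_j}_t-\Phi_t\|_1^2\le\frac{16}{q^2}\,\frac{\E_0|U_j-V|^q}{\E_0e^{-U_j-V}} .
\]
The numerator tends to zero and the denominator to $\E_0e^{-2V}>0$. By \eqref{gmc} and Proposition \ref{prop-crit}, the potentials $V_N$ built from any other mollifier converge to the same $V$, so they form an admissible sequence $U_j$.
\end{proof}

\begin{rk}
The proof of (3) also works under Assumption \ref{ap-sub}. The proof of Theorem \ref{tm-wp} does not extend to the critical charge, because it uses the $H^{-1}$ estimates of Proposition \ref{prop-sub}, which rest on $\eta>0$. Uniqueness among all critical solutions remains open.
\end{rk}

\section{Exponential Ergodicity of Tamed Scheme}\label{sec5}

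Nonexpansiveness of the tamed step also gives a mixing rate that is independent of $N$, $\tau$ and $\nu$. Let $Y^y_n$ denote the scheme started from $y\in H_N$. Let $\mathbb W_2$ be the quadratic Wasserstein distance on $(H_N,\|\cdot\|)$.

\begin{tm}\label{tm-erg}
Under either assumption, and for $\tau\le N^{-2}$, the scheme \eqref{scheme} has a unique invariant probability measure $\pi_{N,\tau}$. For every $y\in H_N$,
\[
\mathbb W_2({\rm Law}(Y^y_n),\pi_{N,\tau})\le e^{-t_n}\big(\|y\|+C\sqrt{\log N}\big).
\]
Under Assumption \ref{ap-sub}, for every $\varepsilon>0$,
\[
\mathbb W_2(\pi_{N,\tau},(P_N)_*\mu)\le C_\varepsilon N^{-\eta/2+\varepsilon}.
\]
Under Assumption \ref{ap-crit}, this distance tends to zero as $N\to\infty$ with $\tau N^2\log N\to0$.
\end{tm}

\begin{proof}
By \eqref{nonexp}, two copies of the scheme with the same noise satisfy
\[
\|Y^y_n-Y^{y'}_n\|\le e^{-t_n}\|y-y'\| .
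\]
The map $T$ is Lipschitz and the noise is Gaussian, so the transition kernel preserves finite second moments. It is thus a strict contraction for $\mathbb W_2$ and has a fixed point $\pi_{N,\tau}$. The pathwise bound excludes any other invariant probability measure.

Start the scheme from $P_N\Phi_0$ and let $n\to\infty$ in \eqref{total}. Since $P_N\Phi_{t_n}$ has law $(P_N)_*\mu$, we obtain
\[
\mathbb W_2(\pi_{N,\tau},(P_N)_*\mu)^2\le C\big(\kappa_N+\tau N^{2-\eta}\log N\big).
\]
With Proposition \ref{prop-lim}, this proves the last two assertions.

The right-hand side is at most $C\log N$, and $\mu(\|P_N\phi\|^2)\le C\log N$ by \eqref{green}. Hence the second moment of $\pi_{N,\tau}$ is at most $C\log N$. The contraction estimate then gives the stated mixing bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS14} E. A\"id\'ekon and Z. Shi, \emph{The Seneta--Heyde scaling for the branching random walk}, Ann. Probab. 42 (2014).

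\bibitem{AHK74} S. Albeverio and R. H{\o}egh-Krohn, \emph{The Wightman axioms and the mass gap for strong interactions of exponential type in two-dimensional space-time}, J. Funct. Anal. 16 (1974).

\bibitem{AKMR23} S. Albeverio, H. Kawabi, S.-R. Mihalache and M. R\"ockner, \emph{Strong uniqueness for Dirichlet operators related to stochastic quantization under exponential/trigonometric interactions on the two-dimensional torus}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 24 (2023).

\bibitem{ASZ09} L. Ambrosio, G. Savar\'e and L. Zambotti, \emph{Existence and stability for Fokker--Planck equations with log-concave reference measure}, Probab. Theory Related Fields 145 (2009).

\bibitem{BH77} J.-B. Baillon and G. Haddad, \emph{Quelques propri\'et\'es des op\'erateurs angle-born\'es et $n$-cycliquement monotones}, Israel J. Math. 26 (1977).

\bibitem{BD21} N. Barashkov and F. C. De Vecchi, \emph{Elliptic stochastic quantization of Sinh-Gordon QFT}, preprint, 2021.

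\bibitem{Ber17} N. Berestycki, \emph{An elementary approach to Gaussian multiplicative chaos}, Electron. Commun. Probab. 22 (2017).

\bibitem{CL26} J. Cai and Z. Liu, \emph{Uniform-in-time strong error estimates of tamed-FEM to superlinear SPDEs driven by multiplicative noise}, arXiv:2606.09173.

\bibitem{CLW26} J. Cai, Z. Liu and X. Wu, \emph{Uniform-in-time weak and ergodic error estimates of a nonlinearity-explicit full discretization for superlinear SPDEs driven by multiplicative noise}, arXiv:2607.19250.

\bibitem{DD03} G. Da Prato and A. Debussche, \emph{Strong solutions to the stochastic quantization equations}, Ann. Probab. 31 (2003).

\bibitem{DRSV14} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, \emph{Renormalization of critical Gaussian multiplicative chaos and KPZ relation}, Comm. Math. Phys. 330 (2014).

\bibitem{DMM19} A. Durmus, S. Majewski and B. Miasojedow, \emph{Analysis of Langevin Monte Carlo via convex optimization}, J. Mach. Learn. Res. 20 (2019).

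\bibitem{Gar20} C. Garban, \emph{Dynamical Liouville}, J. Funct. Anal. 278 (2020).

\bibitem{GV23} C. Garban and V. Vargas, \emph{Harmonic analysis of Gaussian multiplicative chaos on the circle}, preprint, 2023.

\bibitem{HKK21} M. Hoshino, H. Kawabi and S. Kusuoka, \emph{Stochastic quantization associated with the $\exp(\Phi)_2$-quantum field model driven by space-time white noise on the torus}, J. Evol. Equ. 21 (2021).

\bibitem{HKK23} M. Hoshino, H. Kawabi and S. Kusuoka, \emph{Stochastic quantization associated with the $\exp(\Phi)_2$-quantum field model driven by space-time white noise on the torus in the full $L^1$-regime}, Probab. Theory Related Fields 185 (2023).

\bibitem{HOS26} C. Huang, M. Ottobre and G. Simpson, \emph{Non-asymptotic uniform in time error bounds for new and old numerical schemes for SPDEs}, arXiv:2603.18944.

\bibitem{HJK12} M. Hutzenthaler, A. Jentzen and P. E. Kloeden, \emph{Strong convergence of an explicit numerical method for SDEs with nonglobally Lipschitz continuous coefficients}, Ann. Appl. Probab. 22 (2012).

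\bibitem{JK09} A. Jentzen and P. E. Kloeden, \emph{Overcoming the order barrier in the numerical approximation of stochastic partial differential equations with additive space-time noise}, Proc. R. Soc. A 465 (2009).

\bibitem{JSW19} J. Junnila, E. Saksman and C. Webb, \emph{Decompositions of log-correlated fields with applications}, Ann. Appl. Probab. 29 (2019).

\bibitem{Kah85} J.-P. Kahane, \emph{Sur le chaos multiplicatif}, Ann. Sci. Math. Qu\'ebec 9 (1985).

\bibitem{KN25} S. Kusuoka and H. Nagoji, \emph{Stochastic quantization of the weighted exponential QFT}, preprint, 2025.

\bibitem{LS26} Z. Liu and J. Shen, \emph{Geometric ergodicity and optimal error estimates for a class of novel tamed schemes to super-linear stochastic PDEs}, J. Sci. Comput. 109 (2026), Paper No. 61.

\bibitem{MZ21} T. Ma and R. Zhu, \emph{Convergence rate for Galerkin approximation of the stochastic Allen--Cahn equations on 2D torus}, Acta Math. Sin. (Engl. Ser.) 37 (2021).

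\bibitem{ORW21} T. Oh, T. Robert and Y. Wang, \emph{On the parabolic and hyperbolic Liouville equations}, Comm. Math. Phys. 387 (2021).

\bibitem{Pow21} E. Powell, \emph{Critical Gaussian multiplicative chaos: a review}, Markov Process. Related Fields 27 (2021).

\bibitem{QW26} R. Qi and X. Wang, \emph{Long-time error analysis of finite element fully discrete schemes for SPDEs with non-globally Lipschitz coefficients}, arXiv:2603.23167.

\end{thebibliography}

\end{document}
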